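\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand\epsilon{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\ii{\mathrm{i}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cK{\mathcal{K}}
\newcommand\ip[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{On mutually unbiased bases in large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that $\C^d$ contains at least $(\log d)^c$ mutually unbiased bases for every large $d$, where $c>0$ is an absolute constant. In particular the maximal number of such bases tends to infinity with $d$, which answers a question of Klappenecker and R\"otteler.
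\end{abstract}

\maketitle

\section{Introduction}

Two orthonormal bases of $\C^d$ are \emph{unbiased} if $|\ip{x}{y}|^2=1/d$ whenever $x$ belongs to the first and $y$ to the second. Let $N(d)$ be the largest number of mutually unbiased bases of $\C^d$. This paper concerns a question of Klappenecker and R\"otteler \cite{KR}:

\begin{quest}\label{q:main}
Does $N(d)$ tend to infinity with $d$?
\end{quest}

The corresponding statement for orthogonal Latin squares is the theorem of Chowla, Erd\H{o}s and Straus \cite{CES}. For unbiased bases, the standard lower bounds depend on how $d$ factorizes. The first comes from finite fields and tensor products.

\begin{thm}[\cite{Iv,WF}; see also \cite{KR}]\label{thm:prime}
If $d$ is a prime power then $N(d)=d+1$. Moreover $N(d_1d_2)\ge\min\{N(d_1),N(d_2)\}$.
\end{thm}

This gives $N(d)\ge3$ for all $d\geq 2$, and nothing more when $d\equiv2\pmod 4$. The second bound, due to Wocjan and Beth, gives a positive answer to Question \ref{q:main} along the squares.

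\begin{thm}[\cite{WB}]\label{thm:WB}
If there are $k-2$ mutually orthogonal Latin squares of order $m$, then $N(m^2)\ge k$.
\end{thm}

We refer to \cite{MW} for a survey. Large families of \emph{approximately} unbiased bases exist in every dimension \cite{KRSW}. To our knowledge, however, it was not known that $N(d)\ge4$ for all large $d$, or even for all large $d$ that are twice a prime. We answer Question \ref{q:main} in full:

\begin{thm}\label{thm:main}
There are absolute constants $c>0$ and $d_0$ such that $N(d)\ge(\log d)^c$ for every $d\ge d_0$.
\end{thm}

A system of mutually unbiased bases is an isometric copy of a certain finite metric space in complex projective space. Our strategy resembles Kilbane's work \cite{Kil} on isometric embeddings of finite subsets of $\ell_p$. He finds configurations for which every small perturbation of the distances can be realized. Since $p$th powers of distances add over disjoint sets of coordinates, such a configuration can absorb exactly a small tail over which one has no control \cite[Lemma 4.1]{Kil}. A remaining circular dependence is resolved by Brouwer's theorem. Our proof has three analogous steps, with additivity supplied by the identity $|x+y|^2=|x|^2+|y|^2$ for complex numbers at right angles.

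The difficulty lies in the first step. In \cite{Kil}, as in the work of Cohn, Kumar and Minton \cite{CKM} on projective codes, the perturbations are realized by the Submersion Theorem. That theorem is of no use here, since $k$ bases have about $(k-1)d^2$ parameters and must satisfy about $\binom k2d^2$ equations. Instead we restrict to perturbations that are constant on large blocks, and realize them by hand.

The paper is arranged as follows. Section \ref{sec:def} collects the results we quote and our terminology. In Section \ref{sec:perturb} we prove the perturbation result, Theorem \ref{thm:perturb}, for a convenient number of vectors slightly smaller than $d$. In Section \ref{sec:proof} we construct the missing vectors. They disturb the other inner products, but we arrange that the disturbance is of the kind that Theorem \ref{thm:perturb} absorbs. Section \ref{sec:open} contains some questions.

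\begin{rem}
The threshold $d_0$ given by the proof is very large, and we have not tried to optimize $c$. Nothing here bears on small dimensions such as $d=6$.
\end{rem}

\section{Classical Results and Notation}\label{sec:def}

\subsection{Hadamard Matrices and Real Unbiased Bases}
A \emph{Hadamard matrix} is a square matrix with entries $\pm1$ and orthogonal columns. We normalize so that the first column is constant, and call the size of the matrix a \emph{Hadamard order}. Powers of $2$ and products of Hadamard orders are Hadamard orders. We quote the following facts.
\begin{itemize}
\item[(F1)] For all large $x$ there is a Hadamard order in $[x-x^{0.6},x]$. Indeed, $2(p+1)$ is a Hadamard order for every odd prime $p$ \cite{Pal}, and $[y-y^{0.525},y]$ contains a prime for all large $y$ \cite{BHP}.
\item[(F2)] If $k$ is large and $m\ge k^{100}$ is a Hadamard order, then $\R^{m^2}$ has $k$ mutually unbiased \emph{real} orthonormal bases. Indeed, there are more than $\frac13m^{1/91}$ mutually orthogonal Latin squares of order $m$ \cite{CES}, and the construction of \cite{WB} gives real bases when it is applied to a real Hadamard matrix.
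\end{itemize}
We also use Brouwer's fixed point theorem, and the following case of Hall's theorem: a bipartite graph with $n$ vertices on each side and minimum degree at least $n/2$ has a perfect matching.

\subsection{Gadgets}\label{sec:gadget}
From now on $k$ is a sufficiently large power of $2$ and
$$s=k^{-2}.$$
The elements of $[k]=\{1,\dots,k\}$ are called \emph{colours}. The \emph{weight} of a complex number $x$ is $|x|^2$. We call $x$ \emph{axial} if it is real or purely imaginary, and we say that $x$ and $y$ are \emph{in quadrature} if $\operatorname{Re}(x\bar y)=0$. In that case $|\pm x\pm y|^2=|x|^2+|y|^2$ for every choice of signs.

A \emph{gadget} is a finite-dimensional complex Hilbert space with $k$ orthonormal bases, one of each colour. The basis vectors are its \emph{vertices}. For colours $a<b$, the non-zero inner products of a vertex of colour $a$ with a vertex of colour $b$ are the \emph{entries} of the pair $(a,b)$. Entries are always considered up to sign. Note that the entries between a fixed vertex and the vertices of another colour have total weight $1$.

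We need a way of making entries small. Let $Q\ge k$ be a power of $2$, and consider the real functions on the plane $\F_Q^2$. The \emph{point basis} consists of the point masses, and the \emph{Walsh basis} of the normalized additive characters. Fix a different direction for each colour $a$. The $a$th \emph{line basis} consists of the normalized restrictions of the characters to the lines in that direction, taken up to sign. Two different line bases have all $Q^4$ inner products equal to $\pm1/Q$, and so do the point and Walsh bases. A line basis has exactly $Q^3$ non-zero inner products with the point basis, all equal to $\pm Q^{-1/2}$, and the same holds with the Walsh basis.

Suppose that each vertex of a gadget has been declared \emph{thin} or \emph{fat}. Its \emph{blur of order $Q$} is the gadget obtained by tensoring each thin vertex with the point basis and each fat vertex of colour $a$ with the $a$th line basis. An entry $x$ is then replaced by
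\begin{equation}\label{eq:blur}
Q^2\text{ entries }x,\qquad Q^3\text{ entries }x/\sqrt Q,\qquad\text{or}\qquad Q^4\text{ entries }x/Q,
\end{equation}
according as none, one or both of its vertices are fat. The \emph{standard gadget} is the blur of order $k$ of the one-dimensional gadget whose vertices are equal and fat. It has $k^4$ entries $1/k$, of weight $s$, in each pair.

\subsection{Pouring}\label{sec:pour}
A \emph{bin} is a list of complex numbers, which is \emph{full} when its total weight is $1/k$. Suppose we have some partly filled bins and some positive amounts. Suppose also that the sum of the amounts equals the total remaining room, and that no amount exceeds the room in any bin. Going through the bins and the amounts in order, we can fill all the bins so that each amount is either placed whole or cut into two pieces lying in consecutive bins. A whole amount or a first piece is recorded as a real number of that weight, and a second piece as an imaginary number of that weight. Thus the two pieces of an amount are in quadrature. We call this \emph{pouring}. It is the device behind the spectral tetris construction of tight frames \cite{CFMWZ}.

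\section{A Theorem about Perturbations}\label{sec:perturb}

Let $C_0$ be a large absolute constant. In this section all exponents written $O(1)$ are absolute and independent of $C_0$. Let $t,T,q$ be powers of $2$ and let $\cY$ be a non-empty finite set such that
\begin{equation}\label{eq:sizes}
k^{C_0}t|\cY|\le T\le k^{-C_0}t^2,\qquad \log q\ge k^{C_0}\log T .
\end{equation}
Let $R$ and $h\ge k^{100}$ be Hadamard orders, and put
$$L=h^2q^2,\qquad R'=128sT,\qquad \rho=t/4,\qquad M=t\rho L .$$
Let $d$ be a number such that
\begin{equation}\label{eq:w}
w:=R^2L/d\quad\text{satisfies}\quad s<w\le(1+k^{-4})s .
\end{equation}
The vectors of each colour will be indexed by $A\cup B$. Here $A$ is a disjoint union of sets $A_z$ of size $TRL$, indexed by the \emph{large zones} $z\in[128]$. The set $B$ is a disjoint union of copies $B_y$ of $[R'/\rho]\times[M]$, indexed by the \emph{small zones} $y\in\cY$, so $|B_y|=tR'L$. Let $\Pi$ be the orthogonal projection of $\R^B$ onto the functions that do not depend on the first coordinate on any $B_y$.

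A \emph{prescription} consists of the following, for all colours $a\ne b$, all $y,y'\in\cY$ and all $z\in[128]$:
\begin{itemize}
\item a complex number $v_{ab}(y,y')=\overline{v_{ba}(y',y)}$ with weight in $(0,s]$;
\item an axial number $p_{ab}(y,z)$ with weight in $[s/2,2s]$;
\item a set $F_a(y)\subset[128]$ of \emph{free} zones, and a zone $f_{ab}(y,y')=f_{ba}(y',y)\in F_a(y)\cap F_b(y')$.
\end{itemize}
These are required to satisfy, for all $a\ne b$, $y$ and $z$,
\begin{align}
t\sum_{y'}|v_{ab}(y,y')|^2+T\sum_{z'}|p_{ab}(y,z')|^2&=R'-\rho,\tag{P1}\\
t\sum_{y'}|p_{ab}(y',z)|^2+128Tw+\frac{M}{TL}&=R,\tag{P2}
\end{align}
and also
\begin{itemize}
\item[(P3)] for each $a<b$, the pairs $(y,y')$ for which $v_{ab}(y,y')$ is not axial can be matched in twos, so that matched pairs have the same $f_{ab}$ and, up to sign, conjugate values of $v_{ab}$.
\end{itemize}
Conditions (P1) and (P2) are just Parseval's identity for the vectors in the following theorem.

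\begin{thm}\label{thm:perturb}
For every prescription there are vectors $\xi_{a,x}$ and $e_{a,z,j}$ in a Hilbert space, where $a\in[k]$, $x\in A\cup B$, $z\in[128]$ and $j\in[M]$, with the following properties for all $a\ne b$.
\begin{enumerate}
\item The vectors $\xi_{a,x}$, $x\in A$, and $e_{a,z,j}$ together form an orthonormal system. It is orthogonal to the vectors $\xi_{a,x}$, $x\in B$, whose Gram matrix is $I-\Pi$.
\item If $x,x'\in A$ then $|\ip{\xi_{a,x}}{\xi_{b,x'}}|^2=1/d$.
\item If $x\in B_y$ and $x'\in B_{y'}$ then $\ip{\xi_{a,x}}{\xi_{b,x'}}=\pm v_{ab}(y,y')/(R'\sqrt L)$.
\item If $x\in B_y$ and $x'\in A_z$ then $\ip{\xi_{a,x}}{\xi_{b,x'}}$ has the same modulus as $p_{ab}(y,z)/\sqrt{RR'L}$. If $z\notin F_a(y)$, it equals this number up to sign.
\item If $x'\in A_z$ then $\ip{e_{a,z,j}}{\xi_{b,x'}}=\pm|A_z|^{-1/2}$. The vector $e_{a,z,j}$ is orthogonal to all the other vectors of colour $b$.
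\end{enumerate}
\end{thm}

We first reduce the theorem to a problem about counting entries. Consider any set of at most $T$ \emph{zones}, each zone $y$ having a \emph{size} $t_y$ which is a power of $2$ between $k^{C_0}$ and $T$. A \emph{plan} is a finite collection of gadgets of dimension at most $K$, each with a multiplicity in $2^{-\mu}\Z_{\ge0}$, in which every vertex is assigned to a zone. Here $K,\mu\le k^{O(1)}$. Vertices and entries are counted with the multiplicity of their gadget, and multiplicities may be split within $2^{-\mu}\Z$. When we blur a gadget, the new vertices inherit their zones from the old ones.

The \emph{block} $(a,y;b,y')$ consists of the entries between vertices of colour $a$ in $y$ and vertices of colour $b$ in $y'$. A \emph{group} is either a single entry or two entries in quadrature. A block is \emph{filled with weight $p$} if its entries can be arranged in groups, each of total weight $p$, so that the groups have total multiplicity $t_yt_{y'}$. An empty block counts as filled with weight $0$.

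The next lemma extends the construction of Wocjan and Beth. The use of linear functionals over a finite field to spread out repeated pairs goes back to Wilson \cite{Wil}.

\begin{lem}\label{lem:realize}
Suppose that every block $(a,y;b,y')$ of a plan is filled, with weight $P_{ab}(y,y')$. Suppose also that there are Hadamard orders $R_y$ and integers $\rho_y\ge0$ with
$$\sum_{y'}t_{y'}P_{ab}(y,y')=R_y-\rho_y\qquad\text{for all }y\text{ and all }a\ne b.$$
For each $y$, fix a Hadamard matrix $H_y$ of order $R_yq$ and mark $\rho_yq$ of its columns. Then there are vectors $\xi_{a,x}$, where $x$ runs through the disjoint union of the sets $\Omega_y=[t_y]\times\F_q\times[R_yq]$, with the following properties.

The Gram matrix of the vectors of one colour is the projection that acts on the last coordinate of each $\Omega_y$ by removing the span of the marked columns. For $a<b$, $x\in\Omega_y$ and $x'\in\Omega_{y'}$, the number $q\sqrt{R_yR_{y'}}\,\ip{\xi_{a,x}}{\xi_{b,x'}}$ is a signed sum of the entries of one group of the block $(a,y;b,y')$, and is $0$ if the block is empty.
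\end{lem}

\begin{proof}
Divide each zone $y$ into $t_y$ \emph{units}, identified with $\Z/t_y$. In each gadget, send the vertices of a given colour and zone to distinct units of that zone. Then translate all the vertices of colour $a$ by $\tau_a\in\Z/T$, and share the multiplicity of the gadget equally among the $T^k$ choices of $(\tau_a)_a$. Each entry is now spread evenly over the pairs of units of its block. Multiply all multiplicities by $m=2^\mu T^k$. We obtain an ordinary list of gadgets such that
\begin{itemize}
\item the entries between any two units of a non-empty block form exactly $m$ groups;
\item each unit of $y$ contains $m(R_y-\rho_y)$ vertices of each colour;
\item different vertices of one gadget have different \emph{addresses}, an address being a pair (colour, unit).
\end{itemize}
The second point follows by adding up weights.

Let $E\subset\F_q$ be an additive subgroup of order $m$. Let $\pi:\F_q\to E^*$ be the surjective $\F_2$-linear map given by $\pi(\beta)(e)=\operatorname{Tr}(e\beta)$. We claim that there are distinct $\lambda_U\in\F_q$, one for each address $U$, such that
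\begin{equation}\label{eq:generic}
\sum_{i=1}^j\frac{e_i}{\lambda_U+\lambda_{U_i}}\ne0
\end{equation}
whenever $j\le kK$, the addresses $U,U_1,\dots,U_j$ are distinct, and $e_1,\dots,e_j\in E$ are not all zero. Indeed, choose the $\lambda_U$ at random subject to being distinct. As a function of $\lambda_U$, the left side of \eqref{eq:generic} is a non-zero rational function with at most $kK$ zeros. So each condition fails with probability at most $2kK/q$. There are at most $(kT^2m)^{kK+2}$ conditions, and the claim follows from \eqref{eq:sizes}. By duality, \eqref{eq:generic} says that the map
$$o\mapsto\bigl(\pi(o/(\lambda_U+\lambda_{U_i}))\bigr)_{i\le j}$$
from $\F_q$ to $(E^*)^j$ is surjective.

For each pair of addresses in a non-empty block, label its $m$ groups bijectively by the elements of $E^*$. Write $\lambda_v$ for the value of $\lambda$ at the address of a vertex $v$. By the surjectivity just noted, we can choose $o_v\in\F_q$ for the vertices of each gadget, one at a time, so that every entry $\ip v{v'}$ has label $\pi\bigl((o_v+o_{v'})/(\lambda_v+\lambda_{v'})\bigr)$.

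Now take one copy of each gadget for every $(\alpha,\beta)\in\F_q\times\ker\pi$, and form the orthogonal sum of all these copies. Each unit is divided into $q$ \emph{parts}, indexed by $\F_q$. In the copy $(\alpha,\beta)$, put the vertex $v$ in the part $\alpha+\lambda_v\beta+o_v$ of its unit. As $(\alpha,\beta)$ varies, the entry $\ip v{v'}$ visits exactly once each pair of parts $(i,i')$ for which $\pi\bigl((i+i')/(\lambda_v+\lambda_{v'})\bigr)$ equals its label. Hence the entries between any two parts of a non-empty block form exactly one group.

Each part of the zone $y$ contains $(R_y-\rho_y)q$ vertices of colour $a$. Match these with the unmarked columns of $H_y$. For $x=(u,i,l)\in\Omega_y$, let
$$\xi_{a,x}=(R_yq)^{-1/2}\sum_vH_y(l,v)\,v,$$
the sum being over the vertices of colour $a$ in part $i$ of unit $u$. Both properties are now immediate.
\end{proof}

To fill blocks we need gadgets with given entries. These come from the classical construction of orthogonal designs by anticommuting matrices \cite{GS}. We say that $S\subset[k]$ \emph{separates} a pair of colours if it contains exactly one of them.

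\begin{lem}\label{lem:bin}
Let $S$ consist of one or two colours. Consider a full bin with at most $k^3$ terms, taking at most five different non-zero values. There is a gadget which, with a suitable multiplicity, contributes the following entries:
\begin{itemize}
\item to each pair separated by $S$, both $x$ and $\bar x$ with multiplicity $\frac12$, for every non-zero term $x$;
\item to every other pair, the entry $1/k$ with multiplicity $k$.
\end{itemize}
The dimension of the gadget and the reciprocal of its multiplicity are powers of $2$ of size $k^{O(1)}$.
\end{lem}

\begin{proof}
Using binary expansions, write the bin as $x_1,\dots,x_l$, where $x_j$ is repeated $2^{n_j}$ times and $l=O(\log k)$. Let $n=\max n_j$, and put
$$\Gamma_j=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(j-1)}\otimes\begin{pmatrix}0&x_j\\\bar x_j&0\end{pmatrix}\otimes I_2^{\otimes(l-j)}\otimes\begin{pmatrix}1&1\\1&-1\end{pmatrix}^{\otimes n_j}\otimes I_2^{\otimes(n-n_j)}.$$
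These Hermitian matrices of order $\Delta=2^{l+n}$ anticommute and have disjoint supports, and $\Gamma_j^2=2^{n_j}|x_j|^2I$. So $\sqrt k\sum_j\Gamma_j$ is unitary. Give the colours in $S$ the standard basis of $\C^\Delta$, as thin vertices. Give the other colours the columns of this unitary matrix, as fat vertices. Take the blur of order $k$, except that the second colour of $S$, if there is one, uses the Walsh basis in place of the point basis. By Section \ref{sec:gadget}, the multiplicity $(\Delta k^3)^{-1}$ gives the stated entries.
\end{proof}

When we speak of using a bin \emph{across $S$} with some multiplicity, we mean this gadget, with its multiplicity scaled accordingly. The next lemma is the heart of the proof. It says that any small supply of entries can be absorbed, subject to the obvious condition on the total weight.

\begin{lem}\label{lem:absorb}
Let $m\ge k^4$ and $J\le k^{-4}m$ be integers. For each pair $a<b$, let $x^{ab}_1,\dots,x^{ab}_J$ be a list of numbers of weight at most $w$ which is invariant under conjugation, up to order and signs. Suppose that all the lists have the same total weight $G$, and that $mw-G$ is an integer. Then there is a plan with a single zone such that, for every pair, its entries together with the non-zero terms of the list can be arranged in groups of weight $w$ and total multiplicity $m$.
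\end{lem}

\begin{proof}
Put $N_0=J+1$, and write
$$N_0/k=G+\tau+F_0w,\qquad F_0\in\Z_{\ge0},\quad 0\le\tau<w.$$
Let $x_0^{ab}=\sqrt\tau$. For $0\le j\le J$ choose $y_j^{ab}$ in quadrature with $x_j^{ab}$ so that their weights add up to $w$. We treat the superscripts as unordered. Define the integers
$$N_1=\Bigl\lfloor\frac m{2k^2}\Bigr\rfloor,\qquad P=k^2(mw-G)-k(k-2)N_0-kN_1,\qquad F_1=m-(k-1)N_0-(k-2)F_0-P.$$
Since $k^2G\le2J$, we have $m/2\le P\le2m$.

For each pair $\{a,b\}$ take $N_0$ bins, put $x_0^{ab},\dots,x_J^{ab}$ in them, one in each, and pour in $F_0$ amounts $w$. Use these bins across $\{a,b\}$ with multiplicity $\frac12$.

For each colour $a$ take $N_1$ bins. Put in them the numbers $y_j^{ab}$, for all $j$ and all $b\ne a$, and one copy of $\sqrt\tau$. These are $(k-1)N_0+1\le N_1$ numbers, so we may put at most one in each bin. Add $P$ copies of $\ii\sqrt{w-s}$, at most $8k^2$ to each bin. By \eqref{eq:w}, each bin still has room at least $1/k-w-s\ge w$. The total room is
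$$\frac{N_1}k-(k-1)(N_0w-G-\tau)-\tau-P(w-s)=F_1w,$$
as one sees by substituting $N_1/k=mw-G-(k-2)(G+\tau+F_0w)-Ps$. So $F_1>0$, and we pour in $F_1$ amounts $w$. Use these bins across $\{a\}$ with multiplicity $\frac12$.

Fix a pair $a<b$. The sets which do not separate it contribute the entry $1/k$ with multiplicity
$$P_0=\frac k2\Bigl((k-2)N_1+\Bigl(\binom k2-2(k-2)\Bigr)N_0\Bigr)\le\frac m2\le P .$$
Add the standard gadget with multiplicity $(P-P_0)k^{-4}$, so that this multiplicity becomes $P$. The sets which separate the pair are $\{a\}$, $\{b\}$, and the sets $\{a,c\}$ and $\{b,c\}$ with $c\neq a,b$. We form groups as follows.
\begin{itemize}
\item The bins across $\{a\}$ and $\{b\}$ supply $y_j^{ab}$ and $\overline{y_j^{ab}}$ with multiplicity $\frac12$ each, and $\sqrt\tau$ with multiplicity $1$. Since the given list is invariant under conjugation, these form $N_0$ groups with it.
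\item The entries $x_j^{ac}$ from the bins across $\{a,c\}$ are grouped with the entries $y_j^{ac}$ from the bins across $\{a\}$, and likewise for their conjugates and with $b$ in place of $a$. This gives $(k-2)N_0$ groups.
\item The poured amounts give $(k-2)F_0+F_1$ groups.
\item The entries $\ii\sqrt{w-s}$ and $1/k$ give $P$ groups.
\end{itemize}
Every entry has been used, every group has weight $w$, and the total is $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perturb}]
We build a plan. The large zones have size $T$ and the small zones have size $t$. For each large zone $z$ we add an \emph{auxiliary} zone $z^*$ of size $t^*=t^2/(4sT)$. All thin vertices will lie in small or auxiliary zones, and all fat vertices in large zones.

\emph{Step 1: blocks between small zones.} Fix $a<b$ and $y,y'\in\cY$. Since $v=v_{ab}(y,y')$ is small, there are unit vectors $(\cos\alpha,\sin\alpha)$ and $(\cos\beta,\ii\sin\beta)$ in $\C^2$ with inner product $v$. Make them thin vertices of colours $a$ and $b$, in the zones $y$ and $y'$. Complete each to an orthonormal basis, choosing the phase of the new vector so that it has real inner product with the thin vertex of the other colour. The remaining colours use the standard basis. All vertices but the two thin ones are fat, and lie in the zone $f_{ab}(y,y')$. Take the blur of order $Q=4k^2$ with multiplicity $t^2/Q^2$. By \eqref{eq:blur}, this fills the block $(a,y;b,y')$ with single entries $v$.

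For pairs that are matched in (P3) we use conjugate gadgets. When $v$ is axial we share the multiplicity equally between the gadget and its conjugate. Then every block between large zones is invariant under conjugation. The entries between thin and fat vertices are axial and have weight at most $s/4$. In a block $(a,y;b,z)$ they occur only if $z\in F_a(y)$. Their multiplicities are multiples of $t$, and add up to at most $t\cdot8k^3t|\cY|\le tT/2$.

\emph{Step 2: blocks between small and large zones.} Fix $a$ and $y$. For each $b\ne a$ we list the entries that are still needed, in multiples of $t$, to fill every block $(a,y;b,z)$ with weight $|p_{ab}(y,z)|^2$. If $z$ is not free, we need $T$ copies of $p_{ab}(y,z)$. If $z$ is free, we need an axial partner in quadrature for each entry from Step 1, and at least $T/2$ further groups, which we regard as amounts to be poured.

The vertices of colour $a$ placed in $y$ in Step 1 have multiplicity $t\cdot(k-1)t|\cY|$. So by (P1) the total weight of the list is the integer
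$$D=R'-\rho-(k-1)t|\cY|,$$
which does not depend on $b$. Take $kD$ bins for each $b$, and insert the copies and partners one at a time, always into a lightest bin. The amounts have total weight at least $sT/4\ge D/512$. So each bin is left with room at least $1/(512k)-2s\ge2s$, and we can pour in the amounts. Everything on the list has weight at least $s/4$, so each bin has at most $4k+2$ terms.

For each $i\le kD$ form a gadget in $\C^{4k+2}$ as follows. Colour $a$ has the standard basis. Its first vector $u$ is thin and lies in $y$, and all other vertices of the gadget are fat. For $b\ne a$, choose an orthonormal basis whose non-zero inner products with $u$ are $\sqrt k$ times the terms of the $i$th bin of $b$. As the terms are axial, we may take a real basis and multiply some of its vectors by $\ii$. Put each vector that corresponds to a term in the large zone to which that term belongs, and put the remaining fat vertices in any large zones. Take the blur of order $k$ with multiplicity $t/k^3$. All entries are axial, and all blocks between small and large zones are now filled.

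In the same way we fill each block $(a,z^*;b,z)$ with single entries $1/k$. For this we use $T/k$ bins, each consisting of $k$ copies of $1/k$, and the multiplicity $t^*/k^3$. All other blocks involving $z^*$ stay empty.

\emph{Step 3: balancing.} By \eqref{eq:sizes}, the thin vertices of each colour have total multiplicity at most $|\cY|tR'+32t^2\le k^{-C_0}T^2$. So the vertices and entries in large zones have multiplicity at most $k^{O(1)-C_0}T^2$. The entries between large zones have weight at most $s$. These two statements will remain true during this step, and so will invariance under conjugation.

Let $n_a(z)$ be the multiplicity of the vertices of colour $a$ in $z$, and let $G_{ab}(z,z')$ be the total weight of the block $(a,z;b,z')$. By (P2) and the identity $t^*s=M/(TL)$,
\begin{equation}\label{eq:rows}
\sum_{z'}G_{ab}(z,z')=n_a(z)-T(R-128Tw).
\end{equation}
Summing over $z$ shows that $\sum_zn_a(z)$ does not depend on $a$. We can therefore add standard gadgets, each having all its vertices of a given colour in one large zone, until all the $n_a(z)$ are equal. Then $G_{ab}$ is a constant, independent of $a$ and $b$, plus a matrix $D_{ab}$ with zero row and column sums.

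We remove $D_{ab}$ for one pair $a<b$ at a time. Take a power of two $\Lambda=k^{O(1)-C_0}T^2$ exceeding $2\cdot128^2\max|D_{ab}|$. Consider the gadget in $\C^2$ in which colour $b$ has the standard basis rotated through an angle $\theta$, and all other colours have the standard basis. Assign its $2k$ vertices to large zones in all possible ways. If the first vertices of colours $a$ and $b$ lie in $z$ and $z'$, choose $\theta$ with
$$\cos2\theta=-2\cdot128^2D_{ab}(z,z')/\Lambda .$$
Take the blur of order $k$, with all vertices fat, and with multiplicity $\Lambda k^{-2}128^{-2k}$. This adds the same constant to every $n_c(z)$. For each pair of colours other than $(a,b)$, it adds $2\Lambda/128^2$ to the weight of every block, because $\theta$ does not depend on the zones of a third colour. For the pair $(a,b)$ it adds $2\Lambda/128^2-D_{ab}$, because $D_{ab}$ has zero row and column sums.

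At the end all blocks between large zones have the same weight $G$, and all the $n_a(z)$ have the same value $n$. By \eqref{eq:rows}, $T^2w-G=(TR-n)/128$.

\emph{Step 4: blocks between large zones.} Choose $\mu=k^{O(1)}$ so that multiplication by $2^\mu$ turns $T^2w-G$ and all multiplicities so far into integers. After this scaling, and after padding with zeros, each block between large zones is a list of length $J\le k^{-4}m$, where $m=2^\mu T^2$. For every $\zeta\in[128]^k$, apply Lemma \ref{lem:absorb} to the lists given by the blocks $(a,\zeta_a;b,\zeta_b)$. Put the new vertices of colour $a$ in the zone $\zeta_a$, and scale the multiplicities by $2^{-\mu}128^{2-k}$. Each block is treated $128^{k-2}$ times, so it is now filled with weight $w$.

\emph{Step 5.} Apply Lemma \ref{lem:realize}, with $(R_y,\rho_y)$ equal to $(R,0)$ for large zones, $(R',\rho)$ for small zones and $(sT,0)$ for auxiliary zones. The required sums are given by (P1) and (P2). For small zones we use a tensor product of Hadamard matrices of orders $R'/\rho$ and $\rho q$, and mark the columns that are constant in the first factor. Finally, tensor the vectors of colour $a$ with the $a$th of $k$ real unbiased bases of $\R^{h^2}$, which exist by (F2). This divides the inner products between different colours by $\pm h$. The zone $z^*$ now has $t^*sTL=M$ vectors of colour $a$, and we call these $e_{a,z,j}$. Properties (1)--(5) follow from Lemma \ref{lem:realize} and \eqref{eq:w}.
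\end{proof}

\section{The Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $d$ be large, and let $k$ be the largest power of $2$ not exceeding $(\log d)^c$, where $c>0$ is small in terms of $C_0$. We will construct $k$ mutually unbiased bases of $\C^d$. This proves the theorem, with any smaller value of $c$.

\subsection{Parameters}
Let $\lambda=\lceil k^{201}+3\log_2d\rceil$, and let $n$ be the power of $4$ in $[\lambda^3,4\lambda^3)$. We take $\cY$ to consist of seven \emph{regions}, indexed by $\Z/7$. Each region consists of $n+39(k+1)\lambda$ \emph{districts}, and each district consists of $2k$ small zones. Let $t=n^{20}$, and let $T$ be the least power of $2$ that is at least $k^{C_0}t|\cY|$. Then $T\le n^{22}$, and the first condition in \eqref{eq:sizes} holds.

By (F1) we may choose a power of two $q$ and a Hadamard order $h\in[k^{100},4k^{100}]$ so that
$$\omega:=\frac d{128TR'L}\in\Bigl[1+\tfrac14k^{-4},\,1+\tfrac12k^{-4}\Bigr].$$
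Since $q=d^{1/2-o(1)}$, the second condition in \eqref{eq:sizes} holds as well. Let $R$ be the largest Hadamard order for which $|A|+|B|\le d$. By (F1), $R/R'=\omega+O(k^{-5})$. So $w=s(R/R')^2/\omega$ satisfies \eqref{eq:w}. The number of missing vectors of each colour is
$$r=d-|A|-|B|\le T^{1.7}L\le M .$$

We identify a district with the corresponding subset of $B$. It has $S=2ktR'L$ points. Put
$$\kappa=S/d,\qquad \alpha=|A_z|/d,\qquad\epsilon=\sqrt{M/d}.$$
Since $S^2/d=4t^2L/\omega$, we have
\begin{equation}\label{eq:small}
M/S^2\le1/(8d),\qquad r/d\le\epsilon\le\kappa .
\end{equation}
Also $|A_z|\ge S$, and both $\alpha$ and $|B|/d$ are at most $1/128$.

Write $M=h^24^\nu$, and call $m$ \emph{admissible} if $m=1$ or $m=h^24^i$ with $0\le i\le\nu$. For each admissible $m$, fix $k$ real unbiased bases $(\beta^a_j)_{j\in[m]}$, $a\in[k]$, of $\R^m$, using (F2). Every set of at most $M$ elements can be split into at most $h^2+3\nu\le\lambda$ \emph{chunks} of admissible size.

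\subsection{Shelves}
A district is a copy of $[2k]\times[R'/\rho]\times[M]$, and the range of $\Pi$ on it consists of the functions that do not depend on the middle coordinate. Let $\chi_0,\dots,\chi_{2k-1}$ be the columns of a Hadamard matrix of order $2k$. The range is then the orthogonal sum of the \emph{compartments} $\chi_e\otimes\R^M$.

A \emph{shelf} of size $m$ is a set of $m$ real unit vectors in a compartment, whose supports partition the district and whose non-zero values are $\pm\sqrt{m/S}$. Identify $[M]$ with $[h^2]\times[4]^\nu$. For admissible $m$, the \emph{principal} shelf of size $m$ consists of $\chi_e$ times the normalized indicators of the fibres of the projection of $[M]$ onto $[h^2]\times[4]^i$, where $m=h^24^i$, or onto a point if $m=1$. By multiplying principal shelves by the non-constant columns of Hadamard matrices of orders $h^2$ and $4$, we extend any principal shelf to an orthonormal basis of its compartment. This basis consists of at most $\lambda$ shelves of admissible size. When $m=1$, all admissible sizes less than $M$ occur.

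Our aim is to place, for each colour, an orthonormal family of vectors on every shelf. If the vector $g_j$ is placed on the element $\phi_j$ of a shelf, then it contributes $\phi_j(x)g_j$ to the vector indexed by $x$. We will use the following observation. Suppose that two families, placed on shelves of sizes $m$ and $m'$, have all their inner products equal to $\pm\gamma$. Then they contribute
\begin{equation}\label{eq:shelf}
\pm\gamma\sqrt{mm'}/S
\end{equation}
to the inner product at every pair of points of their districts. By Bessel's inequality $mm'|\gamma|^2\le M$, so by \eqref{eq:small} this contribution has weight at most $1/(8d)$.

In each region, call $39\lambda$ of the districts \emph{special}. To each special district $u$ and each colour $a$, attach $k$ further districts of the region, the \emph{$a$-attendants} of $u$, using no district twice. A district is \emph{$a$-ordinary} if it is neither special nor an $a$-attendant. Each region has exactly $n$ of these.

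\subsection{A Model for the Missing Vectors}
Consider the Euclidean space
$$V=\R o\oplus\R^{128}\oplus\bigoplus_{g\in\Z/7}V_g,\qquad V_g=\R\oplus\bigoplus_u\R^{k+1},$$
where $o$ is a unit vector and $u$ runs over the special districts of the region $g$. Let $\zeta_1,\dots,\zeta_{128}$ be the standard basis of $\R^{128}$.

Suppose we are given a \emph{deficit} $\delta_u\in[0,\epsilon]$ for each special district, and that $\sum_u\delta_u=\epsilon-r/d$. Let $v_u\in\R^{k+1}$ have its first $k$ coordinates equal to $\sqrt{\kappa-\delta_u}$ and its last coordinate equal to $\sqrt{\kappa+(k-1)\delta_u}$. Then $\|v_u\|^2=(k+1)\kappa-\delta_u$. So for each colour $b$ there is an orthonormal basis $\sigma^u_{b,0},\dots,\sigma^u_{b,k}$ of $\R^{k+1}$ such that $\sigma^u_{b,0}$ is the $b$th standard basis vector and
\begin{equation}\label{eq:sigma}
\ip{v_u}{\sigma^u_{b,0}}=\sqrt{\kappa-\delta_u},\qquad\ip{v_u}{\sigma^u_{b,j}}=\sqrt\kappa\quad(1\le j\le k).
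\end{equation}
Let $f_g=(\sqrt{n\kappa},(v_u)_u)\in V_g$. Then $\|f_g\|^2=|B|/(7d)-\tau_g$, where $\tau_g$ is the sum of the deficits in the region $g$. Choose $\theta$ with $\epsilon+128\alpha\sin^2\theta=\frac12$, and put
\begin{align*}
\psi&=\sqrt\epsilon\,o+\sum_gf_g+\sqrt\alpha\sum_z\zeta_z,\\
\psi_1&=\sqrt2\Bigl(\sum_gf_g+\sqrt\alpha\cos\theta\sum_z\zeta_z\Bigr),\\
\psi_2&=\sqrt2\Bigl(\sqrt\epsilon\,o+\sqrt\alpha\sin\theta\sum_z(-1)^z\zeta_z\Bigr).
\end{align*}
Since $|A|+|B|+r=d$, these are unit vectors, and $\psi_1\perp\psi_2$. Let
$$W_0=V,\qquad W_1=\psi^\perp,\qquad W_2=\{\psi_1,\psi_2\}^\perp .$$

Each colour will have $M$ copies of $V$. From $\lfloor r/2\rfloor$ of them we will take two of the missing vectors, and if $r$ is odd we will take one from a further copy. Accordingly, partition $[M]$ into sets $I_0,I_1,I_2$ with $|I_2|=\lfloor r/2\rfloor$ and $|I_1|=r-2|I_2|$. Split each of these into at most $\lambda$ chunks. What is left of the copies has to be stored on shelves. Given orthonormal bases of the spaces $W_j$, a \emph{load of type $j$} is a pair $(\upsilon,I)$, where $\upsilon$ is a basis vector of $W_j$ and $I$ is a chunk of $I_j$.

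\begin{lem}\label{lem:brouwer}
We can choose the deficits and the bases, and store the loads in distinct districts, so that the following hold for every load $(\upsilon,I)$.
\begin{enumerate}
\item The vector $\upsilon$ is orthogonal to at least three of $\zeta_1,\dots,\zeta_5$.
\item If the load is stored in the region $g$, then $\upsilon\perp V_{g'}$ unless $g'-g\in\{1,2,4\}$.
\item If $\ip\upsilon o\ne0$ then the load is stored in a special district. If moreover its type is not $1$, then $\upsilon$ is orthogonal to every $V_g$.
\item If the load is stored in a special district $u$, then $\delta_u=\epsilon\ip\upsilon o^2|I|/M$. Special districts that store no load have deficit $0$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that the deficits are given. Let $V'$ be the span of $o$, $\zeta_1,\dots,\zeta_5$ and the spaces $V_g$. Call the $13$ orthonormal vectors $o,\zeta_1,\dots,\zeta_5$ and $f_g/\|f_g\|$ the \emph{nodes}, and list them as $n_1,\dots,n_{13}$. Fix $j$. The compression to $V'$ of the projection onto $W_j$ has the form $I-P$, where $P$ is supported on the span of the nodes. Its matrix entries there satisfy $|P_{il}|\le1/32$. Hence $I-P$ is the sum of the operators $xx^{\mathsf T}$, where $x$ runs over the following list:
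\begin{itemize}
\item the vectors $|P_{il}|^{1/2}(n_i-\operatorname{sgn}(P_{il})n_l)$ for $i<l$;
\item the vectors $(1-\sum_l|P_{il}|)^{1/2}n_i$;
\item an orthonormal basis of $V_g\cap f_g^\perp$, for each $g$.
\end{itemize}
The list has $\dim V'+78$ terms, while $\dim W_j\ge\dim V'+121$. Pad it with zero vectors to length $\dim W_j$. Two real matrices $Y_1,Y_2$ of the same shape with $Y_1Y_1^{\mathsf T}=Y_2Y_2^{\mathsf T}$ differ by an orthogonal matrix on the right. So the list is the projection onto $V'$ of an orthonormal basis of $W_j$. This basis satisfies (1). It also satisfies the second sentence of (3), since for $j\ne1$ the entries of $P$ between $o$ and the $f_g$ vanish.

We store the loads according to their positions in these lists, so that the assignment does not depend on the deficits. Each position involves at most two regions, and any two elements of $\Z/7$ lie in a translate of $\{1,2,4\}$. So each position has a region that satisfies (2). Only $13$ positions in each list involve $o$. They give at most $39\lambda$ loads, which we store in special districts. There are at most $3\lambda\dim V\le n$ other loads, and we store these in districts that are not special.

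It remains to arrange (4). The matrices $(P_{il})$ depend on the deficits only through $\tau=(\tau_g)_g$. They are defined, and continuous, for all $\tau$ in the simplex
$$\Sigma=\Bigl\{\tau\in[0,\infty)^7:\sum_g\tau_g=\epsilon-r/d\Bigr\}.$$
So the numbers $\ip\upsilon o^2$ are continuous functions on $\Sigma$, and the formulae in (4) define continuous functions $\delta_u(\tau)\in[0,\epsilon]$. For the basis of $W_j$ we have $\sum_\upsilon\ip\upsilon o^2=1-j\epsilon$. Therefore
$$\sum_u\delta_u(\tau)=\frac\epsilon M\sum_j|I_j|(1-j\epsilon)=\epsilon-\frac{r\epsilon^2}M=\epsilon-\frac rd .$$
Summing the $\delta_u(\tau)$ over each region thus gives a continuous map from $\Sigma$ to itself. By Brouwer's theorem it has a fixed point $\tau$, and the deficits $\delta_u(\tau)$ are as required.
\end{proof}

\subsection{Filling the Shelves}
Let $E_a$ be a Hilbert space with orthonormal basis $e_{a,z,j}$, where $z\in[128]$ and $j\in[M]$. These vectors will later be identified with those of Theorem \ref{thm:perturb}. Let $\cK$ be the complexification of the orthogonal sum of the following spaces:
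\begin{itemize}
\item one copy of $\R^M$, called the \emph{origin};
\item for each colour $a$ and each special district $u$, a copy $\cK_{a,u}$ of $\R^{k+1}\otimes\R^M$;
\item for each colour $a$ and each region $g$, a copy $\cK_{a,g}$ of $\R^n\otimes\R^{M/n}$;
\item some spaces $\R^m$ with $m$ admissible, called \emph{fillers}, which are specified below.
\end{itemize}
All of $\cK,E_1,\dots,E_k$ are taken to be mutually orthogonal.

For each colour $a$ and each $j\in[M]$ we define an isometry $J_{a,j}:V\to\cK\oplus E_a$. It sends $o$ to the vector $\beta^a_j$ in the origin, and $\zeta_z$ to $e_{a,z,j}$. It sends a vector $v$ in the summand of $V$ indexed by $u$ to $v\otimes\beta^a_j\in\cK_{a,u}$. It sends the unit vector in the summand $\R$ of $V_g$ to the $j$th vector of the orthonormal basis of $\cK_{a,g}$ obtained by tensoring the normalized columns of a Hadamard matrix of order $n$ with the basis $\beta^a$. There is one exception: when $j\in I_1$, we multiply $J_{a,j}$ by $\ii$ on $o^\perp$. For fixed $a$ these isometries have orthogonal ranges.

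Let $X$ be a set of size $r$. The \emph{missing vectors} $\eta_{a,x}$, $x\in X$, are
$$J_{a,j}\psi\quad(j\in I_1)\qquad\text{and}\qquad(J_{a,j}\psi_2\pm\ii J_{a,j}\psi_1)/\sqrt2\quad(j\in I_2).$$
Each of them is the sum of a vector $\sqrt\epsilon\,\beta^a_j$ in the origin, a vector $\pm\ii\sum_gJ^0_{a,j}f_g$, and a combination of the $e_{a,z,j}$ with coefficients of weight $\alpha$. Here $J^0_{a,j}$ denotes $J_{a,j}$ without the exceptional factor.

For each colour $b$ we place families on shelves as follows.
\begin{enumerate}
\item[(S1)] If $u$ stores $(\upsilon,I)$, place $(J_{b,j}\upsilon)_{j\in I}$ on the principal shelf of size $|I|$ in compartment $0$ of $u$.
\item[(S2)] For $a\ne b$, special $u$ and $0\le l\le k$, place the family $(\sigma^u_{b,l}\otimes\beta^b_j)_{j\in[M]}$ from $\cK_{a,u}$ on the principal shelf of size $M$ in compartment $a$. We use the district $u$ if $l=0$, and the $l$th $a$-attendant of $u$ otherwise.
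\item[(S3)] For $a\ne b$ and each region $g$, the tensor product of the standard basis of $\R^n$ with $\beta^b$ is a basis of $\cK_{a,g}$ consisting of $n$ families of size $M/n$. Place these on the principal shelves of that size in compartment $a$ of the $n$ $a$-ordinary districts of $g$.
\item[(S4)] Extend the shelves used so far to bases of their compartments, and decompose each unused compartment starting from its principal shelf of size $1$. In each region, all colours have the same number of empty shelves of each size. Group these into sets consisting of one shelf of each colour, all of the same size $m$ and in the same region. For each set create a filler $\R^m$, and place its basis $\beta^b$ on the shelf of colour $b$.
\end{enumerate}

In (S3) and (S4) we are free to choose which shelves share a copy of $\R^{M/n}$ or a filler. We call a set of shelves that share one a \emph{link}. For colours $b<b'$, say that a pair of districts $(u,u')$ is \emph{taken} by a link if the link has its shelf of colour $b$ in $u$ and its shelf of colour $b'$ in $u'$. Say that the pair is \emph{reserved} if $u$ and $u'$ are both special, or if both belong to a set consisting of one special district and its $a$-attendants for some $a$.

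\begin{lem}\label{lem:hall}
The links can be chosen so that, for any two colours, no pair of districts is taken twice and no reserved pair is taken.
\end{lem}

\begin{proof}
We work in one region, and form the links in rounds. In each round, every colour involved supplies the same number of shelves, lying in distinct districts. For (S3) there is one round for each $a$, of size $n$. For (S4), fix a size $m<M$. Every district has between $1$ and $2k\lambda$ empty shelves of this size in each colour. List them district by district, and deal them cyclically into $2k\lambda$ rounds. Every round then has size at least $n/(2k\lambda)-1\ge4k^3\lambda$.

For two given colours, a district belongs to at most $2k^2\lambda$ reserved or taken pairs at any time, since it has at most $2k\lambda$ shelves of each colour. Within a round we add one colour at a time. Each partial link excludes at most $2k^3\lambda$ shelves of the new colour, and each such shelf is excluded by at most $2k^3\lambda$ partial links. So Hall's theorem provides the required matching.
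\end{proof}

If $I_1=\{j_1\}$ is non-empty, we make one more adjustment. Suppose that the special district $u$ stores a load $(\upsilon,I)$, and let $a\ne b$. Each element of the principal shelf of size $M$ is supported inside the support of one element of the principal shelf of size $|I|$. In (S2), change the signs of the vectors $\sigma^u_{b,0}\otimes\beta^b_j$ so that the following holds:
\begin{itemize}
\item[($*$)] the inner product of the $j$th of these vectors with $\sigma^u_{b,0}\otimes\beta^a_{j_1}$ has the same sign as $\ip{\beta^a_{j_1}}{\beta^b_{j'}}$, where $j'\in I$ indexes the corresponding element of the smaller shelf.
\end{itemize}

For $x\in B$, let $\eta_{b,x}$ be the sum of the contributions of all the shelves of colour $b$ in the district of $x$. The vectors placed on these shelves, together with the missing vectors, form an orthonormal basis of $\cK\oplus E_b$. Hence the $\eta_{b,x}$, $x\in B\cup X$, form a Parseval frame for this space. Their Gram matrix is $\Pi$ on $B$ and the identity on $X$, with no cross terms.

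\begin{lem}\label{lem:inner}
Let $a\ne b$.
\begin{enumerate}
\item If $x\in X$ and $x'\in B\cup X$ then $|\ip{\eta_{a,x}}{\eta_{b,x'}}|^2=1/d$.
\item There are numbers $\gamma_{ab}(y,y')$, of weight at most $1/(4d)$, such that $\ip{\eta_{a,x}}{\eta_{b,x'}}=\pm\gamma_{ab}(y,y')$ for all $x\in B_y$ and $x'\in B_{y'}$. Within each pair of districts, the values that are not axial come in conjugate pairs, up to sign.
\item There are axial numbers $\gamma_a(y,z)$, of weight at most $1/(8d)$, such that for each $x\in B_y$ the component of $\eta_{a,x}$ in $E_a$ is $\pm\sum_z|A_z|^{1/2}\gamma_a(y,z)e_{a,z,j}$ for some $j$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $x'\in X$, the two vectors meet only in the origin, and the weight is $\epsilon^2/M=1/d$. Now let $x'$ lie in the district $u$. Compartment $a$ of $u$ gives an imaginary contribution. By \eqref{eq:sigma} and (S3), its weight is $(\kappa-\delta_u)/S$ if $u$ is special and $\kappa/S=1/d$ otherwise. The only other contribution comes through the origin, from a load $(\upsilon,I)$ stored in $u$. It is real and has weight $\epsilon\ip\upsilon o^2|I|/(MS)$. By Lemma \ref{lem:brouwer}, this equals $\delta_u/S$ if $u$ is special and $0$ otherwise.

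(2) Let $x$ and $x'$ lie in the districts $u$ and $u'$, in the regions $g$ and $g'$. The possible contributions are all axial and of the form \eqref{eq:shelf}. They come from:
\begin{itemize}
\item[(i)] the load in $u$ and compartment $a$ of $u'$, which requires $g'-g\in\{1,2,4\}$;
\item[(ii)] compartment $b$ of $u$ and the load in $u'$, which requires $g-g'\in\{1,2,4\}$;
\item[(iii)] the two loads, through the origin, which requires $u$ and $u'$ to be special;
\item[(iv)] a space $\cK_{c,u''}$ with $c\ne a,b$, which requires $g=g'$;
\item[(v)] a link, which also requires $g=g'$.
\end{itemize}
In case (iv), the pair $(u,u')$ is reserved and determines $c$ and $u''$. Also $u$ and $u'$ are not both special, because $\sigma^{u''}_{a,0}\perp\sigma^{u''}_{b,0}$. The sets $\{0\}$, $\{1,2,4\}$ and $-\{1,2,4\}$ are disjoint in $\Z/7$. So by Lemma \ref{lem:hall} there is at most one contribution, except that (iii) may occur together with (i) or with (ii).

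Suppose that (i) and (iii) both occur; the other case is symmetric. By Lemma \ref{lem:brouwer}(3), the load in $u$ has type $1$, so it is the single vector $J_{a,j_1}\upsilon$. Then (iii) is real and (i) is imaginary. By ($*$), their sum is
$$\pm\bigl(\gamma_1+\ii\gamma_2\,\chi_0(e)\chi_a(e)\bigr),$$
where $\gamma_1$ and $\gamma_2$ are real constants and $e\in[2k]$ indexes the small zone of $x'$ within $u'$. Since $\chi_0\chi_a$ takes each sign equally often, (2) follows.

(3) Only a load $(\upsilon,I)$ stored in the district of $y$ contributes. It gives $\gamma_a(y,z)=\ip\upsilon{\zeta_z}\sqrt{|I|/(S|A_z|)}$, multiplied by $\ii$ if the load has type $1$. The bound follows from \eqref{eq:small} and $|A_z|\ge S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We define a prescription. Choose $v_{ab}(y,y')$ in quadrature with $\gamma_{ab}(y,y')$, and choose an axial $p_{ab}(y,z)$ in quadrature with $\overline{\gamma_a(y,z)}$, so that
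\begin{equation}\label{eq:target}
\frac{|v_{ab}(y,y')|^2}{R'^2L}+|\gamma_{ab}(y,y')|^2=\frac1d=\frac{|p_{ab}(y,z)|^2}{RR'L}+|\gamma_a(y,z)|^2 .
\end{equation}
We take $v_{ab}(y,y')$ real when $\gamma_{ab}(y,y')=0$, and we make these choices for $a<b$ and conjugate them for $a>b$. Since $R'^2L/d=s/\omega$ and $RR'L/d=s(1+O(k^{-5}))$, the weights lie in the required ranges.

Let $F_a(y)$ be the set of $z\in[5]$ with $\gamma_a(y,z)=0$. It depends only on the district of $y$, and by Lemma \ref{lem:brouwer}(1) it has at least three elements. So we can choose $f_{ab}(y,y')\in F_a(y)\cap F_b(y')$ depending only on the two districts. Then (P3) follows from Lemma \ref{lem:inner}(2).

For (P1), let $x\in B_y$. Then $\|\eta_{a,x}\|^2=\rho/R'$. Expand the component of $\eta_{a,x}$ in $\cK$ in the Parseval frame of colour $b$. By Lemma \ref{lem:inner},
$$\frac\rho{R'}=\frac rd+\sum_{y'}|B_{y'}||\gamma_{ab}(y,y')|^2+\sum_z|A_z||\gamma_a(y,z)|^2 .$$
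Subtracting this from $1=(r+|B|+|A|)/d$, multiplying by $R'$ and using \eqref{eq:target} gives (P1). For (P2), expand the $M$ vectors $e_{a,z,j}$ in the Parseval frame of colour $a$, to get
$$M=r\alpha+\sum_y|B_y||A_z||\gamma_a(y,z)|^2 .$$
Hence $\sum_y|B_y|\bigl(1/d-|\gamma_a(y,z)|^2\bigr)=1-|A|/d-M/|A_z|$, and multiplying by $R$ gives (P2).

Apply Theorem \ref{thm:perturb}, and take the orthogonal sum of its Hilbert space with $\cK$. By parts (1) and (5) of that theorem, we may identify its vectors $e_{a,z,j}$ with ours. For each colour $a$, consider the $d$ vectors
$$\xi_{a,x}\quad(x\in A),\qquad \xi_{a,x}+\eta_{a,x}\quad(x\in B),\qquad \eta_{a,x}\quad(x\in X).$$
They are orthonormal, because on $B$ the Gram matrices $I-\Pi$ and $\Pi$ add up to $I$. We check that inner products between different colours have weight $1/d$.
\begin{itemize}
\item On $A\times A$ this is Theorem \ref{thm:perturb}(2).
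\item On $X\times X$ and $X\times B$ it is Lemma \ref{lem:inner}(1).
\item On $X\times A_z$ the weight is $\alpha/|A_z|=1/d$, by Theorem \ref{thm:perturb}(5).
\item On $B_y\times B_{y'}$ the inner product is $\pm v_{ab}(y,y')/(R'\sqrt L)\pm\gamma_{ab}(y,y')$. The two terms are in quadrature, so \eqref{eq:target} applies.
\item On $B_y\times A_z$ the inner product is the number in Theorem \ref{thm:perturb}(4) plus $\pm\gamma_a(y,z)$. If $z$ is free, the second term vanishes, and otherwise the two terms are in quadrature. In both cases \eqref{eq:target} applies.
\end{itemize}
Finally, each vector of one colour gives equality in Bessel's inequality with respect to any other colour. So all $k$ orthonormal systems span the same $d$-dimensional space, and they are mutually unbiased bases of it.
\end{proof}

\section{Further Remarks and Open Problems}\label{sec:open}

The bases we construct are not real, and they cannot be: unless $d$ is $1$, $2$ or a multiple of $4$, the space $\R^d$ does not contain even two unbiased bases. See \cite{BSTW} for the real problem.

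When every prime power factor of $d$ is large, or when $d$ is a square, Theorems \ref{thm:prime} and \ref{thm:WB} give more than Theorem \ref{thm:main}. Our bound is only a power of $\log d$ because Lemma \ref{lem:realize} needs $q$ to be exponential in a power of $k$. Since the bound of \cite{CES} for Latin squares is polynomial, it is natural to ask:

\begin{quest}
Is there a constant $c>0$ such that $N(d)\ge d^c$ for all large $d$?
\end{quest}

Theorem \ref{thm:main} shows that for each $k$ there are only finitely many dimensions with $N(d)<k$. Our proof gives no useful information on which they are, even in the first case.

\begin{quest}
What is the largest $d$ for which $N(d)=3$?
\end{quest}

\end{document}
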